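\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ms}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Least area and the stable norm]
{Rate of convergence of least area to the stable norm in higher dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
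Let $\sigma$ be an $m$-dimensional integral homology class of a closed Riemannian $n$-manifold, with $2\le m\le n-2$. We estimate the amount by which the least area of an integral cycle in $\sigma$ exceeds the stable norm $\|\sigma\|$. On every flat torus this difference is $\cO(\|\sigma\|^{1-2/r})$, where $r=\min\{m,n-m\}$, and for $r\ge3$ the exponent is optimal on every flat torus. On an arbitrary closed manifold the difference is $\cO(\|\sigma\|^{1-2/(3q+2)})$, where $q=n-m$, and for $q\ge 3$ it can be as large as $\|\sigma\|^{1-2/q}$. The upper bounds use lattice rounding and random sampling. The lower bounds use calibrations and an equidistribution estimate for cycles that nearly follow a foliation.
\end{abstract}

\maketitle

\section{Introduction}

We begin by recalling the two least-area problems attached to a homology class (see \cite{FedGMT,FF,Gromov}). Let $M$ be a smooth closed Riemannian manifold of dimension $n$, let $1\le m\le n-1$, and let $q=n-m$ be the codimension. The mass of a current $T$ is written $\ms(T)$. For $\sigma\in H_m(M;\Z)$, the integral problem is
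\begin{equation}\label{PZ}
\cA(\sigma)=\min\big\{\ms(T): T\text{ is an integral cycle in }\sigma\big\}. \tag{P$_\Z$}
\end{equation}
The minimum is attained by the theorem of H.~Federer and W.~H.~Fleming \cite{FF}. Allowing real multiplicities gives the convex problem
\begin{equation}\label{PR}
\|\sigma\|=\min\big\{\ms(T): T\text{ is a normal cycle in the real class of }\sigma\big\}. \tag{P$_\R$}
\end{equation}
This defines a norm on $H_m(M;\R)$, the \emph{stable norm}. Federer \cite{Fed74} proved that
\begin{equation}\label{limit}
\lim_{k\to\infty}\frac{\cA(k\sigma)}{k}=\|\sigma\|.
\end{equation}
Formula \eqref{limit} is a homogenization theorem: cycles with multiplicities in $k^{-1}\Z$ may spread out as $k\to\infty$, and \eqref{PR} is the effective problem. Its error is measured by
\[
\cE(\sigma)=\cA(\sigma)-\|\sigma\|\ge0
\qquad\text{and}\qquad
E_m(t)=\max\big\{\cE(\sigma):\|\sigma\|\le t\big\}.
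\]

The size of the error is known in the two extreme dimensions.
\begin{itemize}
\item If $q=1$ and $M$ is orientable, then $\cE\equiv0$. This is due to Federer \cite{Fed74}.
\item If $m=1$, then $\cE$ is bounded. D.~Burago \cite{Burago} proved this for tori. Proofs for general spaces were given by F.~Cerocchi and A.~Sambusetti \cite{CS} and by B.~Ammann and C.~L\"oh \cite{AL}. H.~V.~Tran and Y.~Yu \cite{TY} used Burago's argument to obtain the optimal rate in the periodic homogenization of convex Hamilton--Jacobi equations.
\end{itemize}
The first result rests on the coarea formula. The second rests on cutting a curve into a bounded number of arcs and rearranging them. Neither tool is available when $2\le m\le n-2$.

In this range, earlier work has mostly asked whether the values of \eqref{PZ} and \eqref{PR} agree, or how large their ratio can be. H.~B.~Lawson \cite{Lawson} studied whether some multiple of a given class on a flat torus attains its stable norm; the special role of dimension two and codimension two already appears there. For the Plateau problem, L.~C.~Young \cite{LCYoung}, F.~Morgan \cite{Morgan} and B.~White \cite{White} found curves whose multiples can be filled more cheaply than by multiples of a least-area filling, and R.~Young \cite{RYoung} bounded the saving for each fixed multiple. Z.~Liu \cite{Liu} showed that for $q\ge2$ the inequality $\cE(\sigma)>0$ holds on a nonempty open set of metrics, and that $\cA(\sigma)/\|\sigma\|$ is unbounded as the metric varies. For a general fixed metric and $2\le m\le n-2$, we know of no published estimate beyond $E_m(t)=o(t)$, which follows from \eqref{limit}.

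The aim of this paper is to find the growth of $E_m(t)$ in the intermediate dimensions. We obtain a power saving on every closed manifold, and the exact exponent on every flat torus.

\subsection{Main results}
Throughout, $2\le m\le n-2$ and $\T^p=\R^p/\Z^p$. The letters $C$ and $c$ denote positive constants that depend only on $M$, unless something else is said. The general statement is the following.

\begin{thm}\label{general}
Let $q=n-m$.
\begin{itemize}
\item[(i)] On every smooth closed Riemannian $n$-manifold,
\begin{equation}\label{gen.upper}
E_m(t)\le C\,t^{1-\frac{2}{3q+2}}\qquad\text{for all }t\ge1 .
\end{equation}
\item[(ii)] Assume $q\ge3$. Let $B$ be a closed connected oriented Riemannian $m$-manifold with first Betti number at least $q$. On the Riemannian product $M=B\times\T^q$,
\begin{equation}\label{gen.lower}
E_m(t)\ge c\,t^{1-\frac2q}\qquad\text{for all large }t .
\end{equation}
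\end{itemize}
\end{thm}

On flat tori the upper and lower bounds match.

\begin{thm}\label{flat}
Let $M=\R^n/\Gamma$ be any flat torus and let $r=\min\{m,n-m\}$. If $r=2$, then $E_m$ is bounded. If $r\ge3$, then
\begin{equation}\label{flat.rate}
c\,t^{1-\frac2r}\le E_m(t)\le C\,t^{1-\frac2r}\qquad\text{for all large }t .
\end{equation}
In both cases the upper bound is achieved by sums of flat subtori with integer multiplicities, and the number of subtori is bounded in terms of $n$.
\end{thm}

The classes that give these lower bounds change direction as $t$ grows. The error can also grow along the multiples of one class.

\begin{thm}\label{multiples}
Let $m\ge5$ and $M=\R^{2m}/\Gamma$, where
\[
\Gamma=\big\{(a+\sqrt2\,b,\;a-\sqrt2\,b): a,b\in\Z^m\big\}.
\]
There is a class $\sigma\in H_m(M;\Z)$ such that
\[
c\,k^{-\frac4m}\le\frac{\cA(k\sigma)}{k}-\|\sigma\|\le C\,k^{-\frac4m}\qquad\text{for all integers }k\ge1 .
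\]
\end{thm}

\begin{rem}
We comment on what these results do and do not settle.
\begin{itemize}
\item[(i)] A manifold $B$ as in Theorem \ref{general}(ii) exists for all $m\ge2$ and all $q$: take a surface of large genus times $\T^{m-2}$. So for $q\ge3$, the best $\gamma$ for which $E_m(t)=\cO(t^{1-\gamma})$ holds on all closed manifolds lies between $2/(3q+2)$ and $2/q$. It is of order $1/q$ uniformly in $m$. We do not determine its exact value.
\item[(ii)] We do not know whether $E_m$ is bounded on every closed manifold when $q=2$.
\item[(iii)] The exponent in \eqref{flat.rate} is optimal for estimates that are uniform in the class. We do not claim that it is attained along the multiples of a single class.
\end{itemize}
\end{rem}

The following consequences are immediate. For (ii), note that $\cE\equiv 0$ on a flat torus in dimensions $1$ and $n-1$, where every class is a multiple of a subtorus.

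\begin{cor}\label{cor}
\leavevmode
\begin{itemize}
\item[(i)] The error in \eqref{limit} is $\cO(k^{-2/(3q+2)})$ on every closed manifold, and $\cO(k^{-2/r})$ on every flat torus.
\item[(ii)] On a flat $n$-torus, and for $1\le m\le n-1$, the analogue of Burago's theorem holds for $m$-cycles if and only if $\min\{m,n-m\}\le2$.
\item[(iii)] The analogue of Burago's theorem fails for $2$-cycles in the product of a surface of genus two with $\T^3$.
\end{itemize}
\end{cor}

\subsection{Organization of the paper}
Section 2 treats flat tori and contains the proofs of Theorems \ref{flat} and \ref{multiples}. Theorem \ref{general} is proved in Section 3. Three lemmas are stated where they are needed and proved in the Appendix.

\section{Flat torus setting}

For an integral current $T$, we write $\mu_T$ for its mass measure and $\tau$ for its unit simple tangent $m$-vector. Since $\cA$ is subadditive and $H_m(M;\Z)$ is finitely generated, on any closed manifold we have
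\begin{equation}\label{linear}
\cA(\sigma)\le C(1+\|\sigma\|).
\end{equation}

Let $M=\R^n/\Gamma$, and let $|\cdot|$ be the Euclidean norm on $\Lambda^m\R^n$. The map $T\mapsto\int\tau\,d\mu_T$ identifies $H_m(M;\Z)$ with $\Lambda^m\Gamma$, and $H_m(M;\R)$ with $\Lambda^m\R^n$. The stable norm is then the mass norm
\begin{equation}\label{massnorm}
\|X\|=\min\Big\{\sum_i|X_i|:\ X=\sum_iX_i,\ X_i\text{ simple}\Big\}.
\end{equation}
One inequality follows by testing against constant forms, and the other by using translation invariant currents. By Carath\'eodory's theorem, the number of terms in \eqref{massnorm} can be bounded in terms of $n$.

A nonzero simple element $P\in\Lambda^m\Gamma$ spans a rational plane, and it is an integer multiple of the product of a basis of the lattice points in that plane. Hence $P$ is represented by a flat subtorus, taken with integer multiplicity, of mass $|P|$.

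\begin{proof}[Proof of Theorem \ref{flat}]
We start with the upper bound. If we round the factors of a simple $p$-vector $X$ to lattice points, the error is of order $|X|^{1-1/p}$. A bounded number of corrections removes this first-order error.

\begin{prop}\label{round}
Let $\Gamma$ be a lattice in $\R^n$ and let $2\le p\le n$. For each simple $X\in\Lambda^p\R^n$ there are simple $P_1,\dots,P_{2pn}\in\Lambda^p\Gamma$ such that
\begin{equation}\label{round.est}
\Big|X-\sum_jP_j\Big|\le C(1+|X|)^{1-\frac2p},
\qquad
\sum_j|P_j|\le|X|+C(1+|X|)^{1-\frac2p},
\end{equation}
where $C$ depends only on $\Gamma$.
\end{prop}

\begin{proof}
For bounded $X$ we take $P_j=0$, so assume that $|X|$ is large. Let $b_1,\dots,b_n$ be a basis of $\Gamma$ and put $N=2pn$. Write $X=N\,U_1\wedge\dots\wedge U_p$, where the $U_i$ are orthogonal and have a common length $L$. Choose $u_i\in\Gamma$ with
\[
U_i-u_i=\sum_{l=1}^nt_{il}\,b_l,\qquad |t_{il}|\le\tfrac12 .
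\]
Let $u=u_1\wedge\dots\wedge u_p$, and let $u[i,l]$ be the same product with $u_i$ replaced by $b_l$. By multilinearity,
\begin{equation}\label{expand}
X=Nu+N\sum_{i,l}t_{il}\,u[i,l]+\cO(L^{p-2}).
\end{equation}
For each $i$ fix an index $i'\ne i$, and choose $w_{il}\in\Gamma$ with $w_{il}=\frac12t_{il}u_{i'}+\cO(1)$. Define $P_{il}^\pm$ by making the two replacements
\[
u_i\longmapsto u_i\pm Nb_l,\qquad u_{i'}\longmapsto u_{i'}\pm w_{il}
\]
in the product $u$. The terms that are odd in the sign cancel, so
\[
P_{il}^++P_{il}^-=2u+Nt_{il}\,u[i,l]+\cO(L^{p-2}).
\]
Summing over the $pn$ pairs $(i,l)$ and using \eqref{expand} gives the first estimate in \eqref{round.est}.

Let $\xi=X/|X|$. Then $P_{il}^\pm=(1\pm\frac12t_{il})L^p\xi+\cO(L^{p-1})$. Any $P$ with $\langle P,\xi\rangle>0$ satisfies
\begin{equation}\label{pyth}
|P|-\langle P,\xi\rangle\le\frac{|P-\langle P,\xi\rangle\xi|^2}{2\langle P,\xi\rangle}.
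\end{equation}
Thus $|P_{il}^\pm|\le\langle P_{il}^\pm,\xi\rangle+CL^{p-2}$. We sum these inequalities and use the first estimate to get the second.
\end{proof}

The Hodge star is an isometry from $\Lambda^m\R^n$ to $\Lambda^q\R^n$ that preserves simple vectors. It maps $\Lambda^m\Gamma$ onto $\Lambda^q\Gamma'$, where $\Gamma'$ is the dual lattice dilated by $\vol(M)^{1/q}$. We may therefore apply Proposition \ref{round} either with $(\Gamma,m)$ or with $(\Gamma',q)$. It follows that every simple $m$-vector has an approximation \eqref{round.est} by $2rn$ simple elements of $\Lambda^m\Gamma$, with exponent $1-2/r$.

Given $\sigma\in\Lambda^m\Gamma$, take an optimal decomposition \eqref{massnorm} and approximate each term in this way. We obtain a bounded number of subtori of total mass at most $\|\sigma\|+C(1+\|\sigma\|)^{1-2/r}$. Their class differs from $\sigma$ by an integral class of norm at most $C(1+\|\sigma\|)^{1-2/r}$, which we represent by multiples of the coordinate subtori. Hence
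\[
\cE(\sigma)\le C(1+\|\sigma\|)^{1-\frac2r}\qquad\text{for }r\ge2 .
\]

We turn to the lower bound. The next lemma says that a cycle with about $k$ sheets cannot follow a foliation that drifts in $p$ independent directions with slope much smaller than $k^{-1/p}$. We state it for a curved base, which is needed in Section 3. Points of $B\times\T^p$ are written $(y,z)$, and $*$ is the Hodge star of $B$.

\begin{lem}\label{slope}
Let $B$ be a closed connected oriented Riemannian $m$-manifold, let $\alpha_1,\dots,\alpha_p$ be linearly independent harmonic $1$-forms on $B$, and let $C_0\ge1$. There is $\delta\in(0,\frac12)$, depending only on these data, with the following property. Let $k\ge1$ and $\theta=\delta^2k^{-1/p}$, and let $S$ be an integral $m$-cycle in $B\times\T^p$ with
\[
\ms(S)\le C_0k,\qquad S(\vol_B)\ge k/C_0 .
\]
Then
\begin{equation}\label{slope.est}
\sum_{j=1}^p\ \sup_{|\beta|\le1}S\big((dz_j-\theta\alpha_j)\wedge*\beta\big)\ge\delta\theta k,
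\end{equation}
where $\beta(y,z)\in T_y^*B$ ranges over continuous fields.
\end{lem}

Assume $r\ge3$, and let $b_1,\dots,b_n$ be a basis of $\Gamma$. For an integer $k\ge1$ and $\theta\in(0,1)$, put
\[
\Xi=(b_1+\theta b_{m+1})\wedge\dots\wedge(b_r+\theta b_{m+r})\wedge b_{r+1}\wedge\dots\wedge b_m,
\qquad \xi=\Xi/|\Xi| .
\]
Let $\sigma_k\in\Lambda^m\Gamma$ be obtained by rounding the coefficients of $k\Xi$, in the basis induced by the $b_i$, to nearest integers. Let $T$ be a minimizer in $\sigma_k$. Both $\|\sigma_k\|$ and $\langle\sigma_k,\xi\rangle$ equal $k|\Xi|+\cO(1)$. Therefore
\begin{equation}\label{tilt}
\frac12\int|\tau-\xi|^2\,d\mu_T=\ms(T)-\langle\sigma_k,\xi\rangle\le\cE(\sigma_k)+C .
\end{equation}

Define $\Phi:M\to\T^m\times\T^r$ by
\[
\Phi\Big(\sum_ix_ib_i\Big)=(x_1,\dots,x_m;\,x_{m+1},\dots,x_{m+r}),
\]
and let $S=\Phi_\#T$. We use Lemma \ref{slope} with $B=\T^m$, $p=r$ and $\alpha_j=dy_j$. We have $S(\vol_B)=k$. By \eqref{linear}, $\ms(S)\le C\ms(T)\le C_0k$ with $C_0$ independent of $k$ and $\theta$. Take the corresponding $\delta$ and set $\theta=\delta^2k^{-1/r}$.

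Each form $\Phi^*(dz_j-\theta\,dy_j)$ vanishes on the plane of $\xi$. So the left side of \eqref{slope.est} is at most $C\int|\tau-\xi|\,d\mu_T$. By the Cauchy--Schwarz inequality and \eqref{tilt},
\[
\delta^3k^{1-\frac1r}\le Ck^{\frac12}\big(\cE(\sigma_k)+C\big)^{\frac12}.
\]
Thus $\cE(\sigma_k)\ge ck^{1-2/r}-C$. Since $\|\sigma_k\|\le Ck$ for every $k$, the lower bound in \eqref{flat.rate} follows.
\end{proof}

For Theorem \ref{multiples} we need a variant of Lemma \ref{slope} for planes that are far from rational. For an $m$-vector $\tau$ in $\R^m\times\R^q$, let $\tau_j$ be its component in $\Lambda^{m-j}\R^m\otimes\Lambda^j\R^q$. The coordinates are $(y,z)$, and $dy=dy_1\wedge\dots\wedge dy_m$.

\begin{lem}\label{box}
Suppose that the box $(0,L)^m\times(0,w)^q$ projects injectively to $M=(\R^m\times\R^q)/\Gamma$. If $T$ is an integral $m$-cycle in $M$ with $\ms(T)\le L^m/2$, then
\[
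|T(dy)|\le C\,\frac Lw\int|\tau_1|\,d\mu_T ,
\]
where $C$ depends only on $m$ and $q$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{multiples}]
Let $e_i$ and $f_i$ be the standard bases of the two factors of $\R^m\times\R^m$, and put $e=e_1\wedge\dots\wedge e_m$ and $f=f_1\wedge\dots\wedge f_m$. The vectors $a_i=e_i+f_i$ and $b_i=\sqrt2\,(e_i-f_i)$ form a basis of $\Gamma$. We take
\[
\sigma=4^m(e+f)=\bigwedge_{i=1}^m(2a_i+\sqrt2\,b_i)+\bigwedge_{i=1}^m(2a_i-\sqrt2\,b_i).
\]
The odd powers of $\sqrt2$ cancel, so $\sigma$ is integral.

The form $\varphi=\langle e+f,\cdot\rangle$ is a classical calibration. We need the quantitative statement
\begin{equation}\label{calib}
\varphi(\tau)\le1-\tfrac13|\tau_1|^2\qquad\text{for every unit simple }\tau .
\end{equation}
To prove it, use principal angles to write $\tau=\bigwedge_i(c_iv_i+s_iv_i')$. Here $(v_i)$ and $(v_i')$ are orthonormal bases of the two factors, $c_i,s_i\ge0$, and $c_i^2+s_i^2=1$. Then $|\tau_0|=\prod c_i$ and $|\tau_m|=\prod s_i$. The Cauchy--Schwarz inequality gives
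\[
|\tau_1|\,|\tau_{m-1}|\ge\sum_i\Big(s_i\prod_{j\ne i}c_j\Big)\Big(c_i\prod_{j\ne i}s_j\Big)=m\,|\tau_0|\,|\tau_m| .
\]
The indices $0,1,m-1,m$ are distinct, and hence
\[
\varphi(\tau)^2\le|\tau_0|^2+|\tau_m|^2+\frac{|\tau_1|^2+|\tau_{m-1}|^2}{m}\le1-\tfrac23|\tau_1|^2 .
\]
This proves \eqref{calib}. In particular, $\|\sigma\|=\varphi(\sigma)=2\cdot4^m$.

Let $T$ be a minimizer in $k\sigma$. By \eqref{calib}, $\int|\tau_1|^2\,d\mu_T\le3\cE(k\sigma)$. Every nonzero $(y,z)\in\Gamma$ has an index $i$ for which $y_iz_i$ is a nonzero integer. So the box $(0,L)^m\times(0,1/L)^m$ projects injectively for every $L>0$. Lemma \ref{box} with $L^m=2\ms(T)\le Ck$ gives
\[
4^mk\le Ck^{\frac2m}\big(k\,\cE(k\sigma)\big)^{\frac12},
\]
which is the lower bound.

For the upper bound, we first choose finitely many simple $P_i\in\Lambda^m\Gamma$ with $\langle P_i,e\rangle>0$ whose convex cone $K$ contains a neighborhood of $e$. This is possible for the following reason. The directions of simple elements of $\Lambda^m\Gamma$ with positive $e$-component approximate $e$, and they approximate each of the other coordinate $m$-vectors with either sign. The convex hull of these limit vectors has $e/2$ in its interior, and this persists under small perturbations.

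Let $g(y,z)=(\lambda y,\lambda^{-1}z)$, where $\lambda$ is a power of the unit $3+2\sqrt2$. Then $g\Gamma=\Gamma$. Since $\lambda^{-m}gP_i\to\langle P_i,e\rangle e$ as $\lambda\to\infty$, we can fix $\lambda>1$ so that $gK\subset K$. By taking integer parts of coefficients, any $X\in K$ can be written as
\[
X=\sum_in_iP_i+X',\qquad n_i\in\Z,\quad 0\le n_i\le C|X|,\quad X'\in K,\quad |X'|\le C .
\]
Choose $J\ge0$ with $\lambda^{mJ}\le k<\lambda^{m(J+1)}$. Apply this splitting to the bounded element $X_J=g^{-J}(4^mke)$ of $K$, then to $X_{J-1}=gX_J'$, and so on down to $X_0$. The result is
\[
4^mke=\sum_{j=0}^J\sum_in_{ij}\,g^jP_i+\cO(1),\qquad 0\le n_{ij}\le C .
\]
We have $g^jP_i=\lambda^{mj}\langle P_i,e\rangle e+\cO(\lambda^{(m-2)j})$, with error orthogonal to $e$. So \eqref{pyth} gives $|g^jP_i|\le\langle g^jP_i,e\rangle+C\lambda^{(m-4)j}$. Since $m\ge5$, the corresponding subtori have total mass at most $4^mk+Ck^{1-4/m}$. The same argument applies to $4^mkf$. What remains of $k\sigma$ is a bounded integral class, and therefore $\cE(k\sigma)\le Ck^{1-4/m}$.
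\end{proof}

\section{General Riemannian setting}

\subsection{Setting and reductions}
We embed $M$ isometrically in some $\R^N$, and let $\pi$ be the nearest point projection from a closed tubular neighborhood onto $M$.

The following lemma reduces Theorem \ref{general}(i) to the construction of an integral current that need not be a cycle, but that becomes one after a small \emph{real} correction.

\begin{lem}\label{close}
There is $s_0>0$, depending only on $M$, with the following property. Let $\sigma\in H_m(M;\Z)$. Let $R$ be an integral $m$-current and $A$ a normal $m$-current in $M$ such that $R-A$ is a cycle in the real class of $\sigma$. Then, for $0<s\le s_0$,
\[
\cA(\sigma)\le\ms(R)+C\big(\ms(A)+s\,\ms(\partial R)+s^{-q}\big).
\]
\end{lem}

We shall build the correction from the heat flow. Using the metric and the Riemannian measure, we identify currents with distributional forms, so that $\partial$ becomes $d^*$. Let $H_t=e^{-t\Delta}$, where $\Delta=dd^*+d^*d$. Let $\Pi$ be the $L^2$-orthogonal projection onto closed forms. The short-time expansion of the heat kernel $K_t$ on forms (see \cite[Chapter 2]{BGV}) gives
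\begin{equation}\label{kernel}
|K_t(x,x')|+\sqrt t\,|\nabla_xK_t(x,x')|\le Ct^{-\frac n2}\Big(1+\frac{\dist(x,x')}{\sqrt t}\Big)^{-n-1}
\end{equation}
for $0<t\le2$.

\subsection{Proof of Theorem \ref{general}(i)}
Fix $\sigma$ and put $k=\|\sigma\|+1$. By \eqref{linear}, we may assume that $k$ is large. We use two small scales,
\begin{equation}\label{scales}
h=k^{-\frac1{3q+2}},\qquad s=h^3,\qquad\text{for which}\qquad kh^2=\frac{ks}{h}=s^{-q}=k^{1-\frac2{3q+2}} .
\end{equation}
By \eqref{limit}, some positive multiple $Z$ of an integral cycle lies in the real class of $\sigma$ and has $\ms(Z)\le k$. We first smooth $Z$ at scale $h$ and write the result as a superposition of discs.

\begin{prop}\label{discs}
There is a finite measure $\nu$ on a family of integral $m$-currents $D$ in $M$ such that $Z_h=\int D\,d\nu$ agrees with $Z$ on closed forms, and
\begin{equation}\label{discs.mass}
\int\ms(D)\,d\nu\le(1+Ch^2)k,\qquad\int\ms(\partial D)\,d\nu\le\frac{Ck}h .
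\end{equation}
Moreover, each $D$ satisfies
\begin{equation}\label{discs.reg}
\ms(D)\le C,\qquad \mu_{\partial D}\big(B(x,\varrho)\big)\le C\varrho^{m-1}\quad\text{for all }x\in M,\ \varrho>0 .
\end{equation}
\end{prop}

\begin{proof}
For $\mu_Z$-almost every $x$, the tangent $m$-vector $\tau(x)$ of $Z$ spans a plane $V_x\subset T_xM$. For $b\in V_x^\perp\subset\R^N$ with $|b|<h$, let $F_{x,b}$ be the flat disc
\[
\{x+b+v:\ v\in V_x,\ |v|^2+|b|^2<h^2\},
\]
oriented by $\tau(x)$. Put $D_{x,b}=\pi_\#F_{x,b}$ and $d\nu=|B_h|^{-1}\,db\,d\mu_Z(x)$, where $B_h$ is the ball of radius $h$ about $0$ in $\R^N$. By Fubini's theorem,
\[
Z_h=\frac1{|B_h|}\int_{B_h}\big(\pi(\cdot+a)\big)_\#Z\,da .
\]
Each map $\pi(\cdot+a):M\to M$ is homotopic to the identity, so $Z_h$ and $Z$ agree on closed forms. In the same way,
\[
\int\ms(D)\,d\nu\le\int\frac1{|B_h|}\int_{B_h}\big|\Lambda^mD\pi(x+a)\,\tau(x)\big|\,da\,d\mu_Z(x).
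\]
The inner integrand equals $1$ at $a=0$ and has uniformly bounded second derivatives in $a$ near $0$. Its linear part averages to zero over $B_h$. This proves the first bound in \eqref{discs.mass}. The second follows from $\int\ms(\partial F_{x,b})\,db=Ch^{N-1}$.

Finally, $|D\pi(x+a)v-v|\le Ch|v|$ for $v\in V_x$ and $|a|\le h$. For small $h$, the map $\pi$ is therefore $2$-bi-Lipschitz on each closed disc. This gives \eqref{discs.reg}.
\end{proof}

We now sample the discs. Let $D_1,D_2,\dots$ be the finitely many points of a Poisson process with intensity $\nu$. Put
\begin{equation}\label{RA}
R=\sum_iD_i,\qquad Y=R-Z_h,\qquad A=\int_0^{s^2}dH_t\partial R\,dt+\Pi H_{s^2}Y .
\end{equation}
Smoothing a random sample by the heat flow and then estimating it in $L^2$ is a device used for random matching of points by L.~Ambrosio, F.~Stra and D.~Trevisan \cite{AST}.

\begin{prop}\label{sample}
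Almost surely, $A$ is a normal current and $R-A$ is a cycle in the real class of $\sigma$. Moreover,
\[
\Ex\,\ms(R)\le(1+Ch^2)k,\qquad \Ex\big[\ms(A)+s\,\ms(\partial R)\big]\le Cs^{-q}.
\]
\end{prop}

\begin{proof}
The bounds on $\Ex\,\ms(R)$ and $s\,\Ex\,\ms(\partial R)$ follow from \eqref{discs.mass} and \eqref{scales}. By \eqref{kernel}, $\ms(dH_t\partial R)\le Ct^{-1/2}\ms(\partial R)$. So the first term of $A$ has mass at most $Cs\,\ms(\partial R)$. The second term is a smooth form.

Let $\omega$ be a smooth closed $m$-form. Then $H_t\omega$ is closed, and
\[
\omega=\int_0^{s^2}dd^*H_t\omega\,dt+H_{s^2}\omega .
\]
We apply $Y$ and use $\partial Y=\partial R$ and $\Pi\omega=\omega$. This gives $Y(\omega)=A(\omega)$, that is, $(R-A)(\omega)=Z(\omega)$. Taking $\omega$ exact shows that $\partial A=\partial R$. Hence $A$ is normal, and $R-A$ lies in the real class of $\sigma$.

It remains to estimate $\Pi H_{s^2}Y$. Fix one of the discs $D$. For $0<t\le1$, \eqref{kernel} and \eqref{discs.reg} give $\|H_{2t}\partial D\|_{L^\infty}\le Ct^{(m-1-n)/2}$. Thus
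\[
\|H_t\partial D\|_{L^2}^2=\partial D(H_{2t}\partial D)\le Ct^{-\frac{q+1}2}\,\ms(\partial D).
\]
For $t\ge1$ we have $\|H_t\partial D\|_{L^2}\le e^{-c(t-1)}\|H_1\partial D\|_{L^2}$, because $\partial D$ vanishes on harmonic forms. Since $d^*\Pi=d^*$,
\[
\frac{d}{dt}\|\Pi H_tD\|_{L^2}^2=-2\|d^*\Pi H_tD\|_{L^2}^2=-2\|H_t\partial D\|_{L^2}^2 .
\]
As $t\to\infty$, $\Pi H_tD$ tends to the harmonic part of $D$, whose squared norm is at most $C\ms(D)^2\le C\ms(D)$. We integrate from $s^2$ to $\infty$ and use $q\ge2$ to get
\[
\|\Pi H_{s^2}D\|_{L^2}^2\le C\ms(D)+Cs^{1-q}\,\ms(\partial D).
\]
The variance formula for Poisson sums, together with \eqref{discs.mass} and \eqref{scales}, now yields
\[
\Ex\|\Pi H_{s^2}Y\|_{L^2}^2=\int\|\Pi H_{s^2}D\|_{L^2}^2\,d\nu\le C\,\frac kh\,s^{1-q}=Cs^{-2q}.
\]
The mass of a smooth form is at most a constant times its $L^2$ norm, so $\Ex\,\ms(A)\le Cs^{-q}$.
\end{proof}

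We apply Lemma \ref{close} to each realization of \eqref{RA} and take expectations. By Proposition \ref{sample} and \eqref{scales},
\[
\cA(\sigma)\le(1+Ch^2)k+Cs^{-q}\le\|\sigma\|+Ck^{1-\frac2{3q+2}} .
\]
This proves \eqref{gen.upper}.\qed

\subsection{Proof of Theorem \ref{general}(ii)}
We follow the proof of the lower bound in Theorem \ref{flat}. The constant calibration is replaced by a form that calibrates up to an error $\cO(\theta^4)$.

Choose linearly independent harmonic $1$-forms $\alpha_1,\dots,\alpha_q$ on $B$, and let $\theta\in(0,1)$. In a local oriented orthonormal frame $e_1,\dots,e_m$ of $B$, put $e=e_1\wedge\dots\wedge e_m$ and
\[
\Xi=\bigwedge_{i=1}^m\Big(e_i+\theta\sum_j\alpha_j(e_i)\,\partial_{z_j}\Big)=e+\theta a+\cO(\theta^2).
\]
This field does not depend on the frame. The $m$-vector $a$ is dual to $\sum_jdz_j\wedge*\alpha_j$. Each term of the remainder has at least two vertical factors, so the remainder is orthogonal to $e$ and $a$. The current
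\[
Z(\omega)=\int_M\omega(\Xi)\,d\!\vol=\int_M\omega\wedge(dz_1-\theta\alpha_1)\wedge\dots\wedge(dz_q-\theta\alpha_q)
\]
is a cycle, because the $\alpha_j$ are closed. Let $v=(1-\frac12\theta^2|a|^2)e+\theta a$. Its dual form
\[
\varphi=\big(1-\tfrac12\theta^2|a|^2\big)\vol_B+\theta\sum_jdz_j\wedge*\alpha_j
\]
is closed, because $|a|$ depends only on $y$ and the $\alpha_j$ are coclosed. Direct computation gives
\begin{equation}\label{almost}
|v|^2=1+\cO(\theta^4),\qquad|\Xi|=\varphi(\Xi)+\cO(\theta^4),\qquad|v-\Xi|=\cO(\theta^2).
\end{equation}

The integral classes form a lattice in $H_m(M;\R)$. So we can choose an integral class $\sigma_k$ within distance $C$ of the class of $kZ$. Let $T$ be a minimizer in $\sigma_k$. Then $\ms(T)\le Ck$ and $T(\vol_B)=k\vol(B)+\cO(1)$, uniformly in $\theta$. By \eqref{almost},
\[
\|\sigma_k\|\le k\ms(Z)+C\le T(\varphi)+C(1+k\theta^4).
\]
Since $\frac12|\tau-v|^2=1-\varphi(\tau)+\cO(\theta^4)$, we conclude that
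\begin{equation}\label{tilt2}
\int|\tau-\Xi|^2\,d\mu_T\le C\big(\cE(\sigma_k)+1+k\theta^4\big).
\end{equation}

For large $k$, Lemma \ref{slope} applies to $S=T$ with $p=q$ and a fixed $C_0$. Take $\theta=\delta^2k^{-1/q}$. The forms in \eqref{slope.est} vanish on $\Xi$, so $\delta\theta k\le C\int|\tau-\Xi|\,d\mu_T$. With \eqref{tilt2}, this gives
\[
\cE(\sigma_k)\ge c\,\theta^2k-C(1+k\theta^4).
\]
As $k\to\infty$ we have $\theta\to0$, and $\theta^2k=\delta^4k^{1-2/q}\to\infty$ because $q\ge3$. Hence $\cE(\sigma_k)\ge ck^{1-2/q}$ for all large $k$. Since $\|\sigma_k\|\le Ck$, this proves \eqref{gen.lower}.\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{slope}]
The last step below is a version of W.~K.~Allard's strong constancy lemma \cite{Allard}, proved by singular integrals as in \cite{DDG}. In this proof, constants depend on $B$, the $\alpha_j$ and $C_0$, but not on $\delta$ or $k$.

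Let $X=B\times\T^p$. Define a signed measure $\rho$ and $T^*B$-valued measures $\eta_j$ on $X$ by
\[
\int\psi\,d\rho=S(\psi\vol_B),\qquad
\int\langle\beta,d\eta_j\rangle=S\big((dz_j-\theta\alpha_j)\wedge*\beta\big).
\]
Suppose that \eqref{slope.est} fails, that is,
\begin{equation}\label{contra}
\sum_j|\eta_j|(X)<\delta\theta k .
\end{equation}
Write $\partial_j=\partial/\partial z_j$. For smooth $\beta$ we have
\[
d(*\beta)=(\dv_y\beta)\vol_B+\sum_jdz_j\wedge*\partial_j\beta .
\]
Since $S$ is a cycle, it follows that, in the sense of distributions,
\begin{equation}\label{cont}
d_y\rho+\theta\sum_j\alpha_j\,\partial_j\rho+\sum_j\partial_j\eta_j=0 .
\end{equation}

By the area formula for the projection to $B$, there are integers $\kappa(y,z)$ such that
\begin{equation}\label{area}
\int\psi\,d\rho=\int_B\sum_z\kappa(y,z)\psi(y,z)\,dy,\qquad\int_B\sum_z|\kappa(y,z)|\,dy\le\ms(S).
\end{equation}
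Put $w=\delta k^{-1/p}$, so that $\theta=\delta w$. Let $\chi_w$ be a standard mollifier on $\T^p$ supported in the ball of radius $w$. Let $f\in L^1(X)$ be the convolution of $\rho$ with $\chi_w$ in the variable $z$. Because the $\kappa(y,z)$ are integers, \eqref{area} implies
\begin{equation}\label{support}
\vol\{f\ne0\}\le Cw^pk=C\delta^p .
\end{equation}

We convolve \eqref{cont} with $\chi_w$ and use \eqref{contra} and $\|\nabla\chi_w\|_{L^1}\le C/w$. This shows that $d_yf$ has total variation at most $C\theta k/w=C\delta k$. Let $\bar f(z)$ be the mean of $f(\cdot,z)$ over $B$. The Poincar\'e inequality on $B$ gives
\begin{equation}\label{poinc}
\|f-\bar f\|_{L^1(X)}\le C\delta k .
\end{equation}

Next, we pair the convolved equation with $\alpha_i$ and integrate over $B$. The first term drops out, since $\dv\alpha_i=0$. After dividing by $\theta$ we obtain
\[
\sum_j\partial_j\big(G_{ij}\bar f+F_{ij}\big)=0,\qquad G_{ij}=\int_B\langle\alpha_i,\alpha_j\rangle\,dy,
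\]
where
\[
F_{ij}(z)=\int_B\langle\alpha_i,\alpha_j\rangle(f-\bar f)\,dy+\frac1\theta\int_X\chi_w(z-z')\,\langle\alpha_i(y),d\eta_j(y,z')\rangle .
\]
The functions $\bar f$ and $F_{ij}$ are smooth on $\T^p$. By \eqref{contra} and \eqref{poinc}, $\|F_{ij}\|_{L^1}\le C\delta k$. The Gram matrix $G$ is invertible. With $F'=-G^{-1}F$ we therefore have $\partial_l\bar f=\sum_j\partial_jF'_{lj}$, and so
\[
\bar f-\ell=\sum_{l,j}\Big(\sum_i\partial_i^2\Big)^{-1}\partial_l\partial_jF'_{lj},
\qquad \ell=\int_{\T^p}\bar f\,dz=\frac{S(\vol_B)}{\vol(B)}\ge ck .
\]
The second-order Riesz transforms on $\T^p$ are of weak type $(1,1)$ by the Calder\'on--Zygmund theorem (see \cite{Stein}). Hence
\begin{equation}\label{weak}
\vol\{z\in\T^p:\bar f(z)<\ell/2\}\le\frac{C\delta k}{\ell}\le C\delta .
\end{equation}

For small $\delta$, \eqref{support} and \eqref{weak} show that $f=0$ and $\bar f\ge\ell/2$ on a set of at least half the volume of $X$. Then $\|f-\bar f\|_{L^1(X)}\ge ck$. This contradicts \eqref{poinc} once $\delta$ is small enough.
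\end{proof}

\begin{proof}[Proof of Lemma \ref{box}]
Let $Q$ be the box. Choose $\chi\in C_c^\infty((0,w)^q)$ with $\int\chi=w^q$ and $|\nabla\chi|\le C/w$. For $x\in M$, use $(y,z)\in Q$ as coordinates on the translate $x+Q$. Define $g_x\in L^1((0,L)^m)$ by
\[
\int\psi\,g_x\,dy=T\big(\psi(y)\chi(z)\,dy\big).
\]
As in \eqref{area}, $g_x(y)=\sum_z\kappa(y,z)\chi(z)$ with integers $\kappa(y,z)$. Hence $g_x$ vanishes outside a set of measure at most $\ms(T)\le L^m/2$.

For $\psi\in C_c^\infty((0,L)^m)$, the identity $T\big(d(\psi\chi\,{*dy_i})\big)=0$ reads
\[
\int\frac{\partial\psi}{\partial y_i}\,g_x\,dy=-T\big(\psi\,d\chi\wedge*dy_i\big).
\]
The right side involves only the component $\tau_1$. So $g_x$ has total variation at most $Cw^{-1}\int_{x+Q}|\tau_1|\,d\mu_T$. The Poincar\'e inequality for functions that vanish on half of a cube gives
\[
\Big|\int g_x\,dy\Big|\le C\,\frac Lw\int_{x+Q}|\tau_1|\,d\mu_T .
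\]
We integrate over $x\in M$. The lemma follows, because
\[
\int_M\int g_x\,dy\,dx=L^mw^q\,T(dy),\qquad
\int_M\int_{x+Q}|\tau_1|\,d\mu_T\,dx=L^mw^q\int|\tau_1|\,d\mu_T .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{close}]
We use two results of Federer and Fleming (see \cite{FF} and \cite[4.2.9 and \S4.4]{FedGMT}). The first is the deformation theorem for the cubical grid of side $s$ in $\R^N$. It gives
\[
A=P+Q+\partial S,
\]
where $P$ is a real cellular $m$-chain of the grid, $Q$ and $S$ are normal, all three are supported within distance $Cs$ of $M$, and
\begin{equation}\label{deform}
\ms(P)\le C\big(\ms(A)+s\,\ms(\partial A)\big),\qquad\ms(Q)\le Cs\,\ms(\partial A).
\end{equation}
The current $Q$ is the trace of $\partial A$ under a homotopy. It is integral, since $\partial A=\partial R$ is integral.

Let $K$ be the complex formed by all grid cubes that meet the $Cs$-neighborhood of $M$, together with their faces. It has at most $Cs^{-n}$ cells. For $s\le s_0$ it lies in the domain of $\pi$. The second result is that the inclusion of integer cellular chains into integral currents in $K$ induces an isomorphism in homology, and likewise for real cellular chains and normal currents.

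Fix an integral cycle $T_0$ in $\sigma$. The integral current $R-Q-T_0$ has boundary $\partial P$. So $\partial P$ has integer coefficients and bounds an integer cellular chain of $K$. After adding a suitable integer cellular cycle to that chain, we obtain an integer cellular chain $P'$ such that $R-Q-T_0-P'$ bounds an integral current in $K$. Now
\[
P'-P=(R-A-T_0)+\partial S-(R-Q-T_0-P'),
\]
and each term on the right bounds a normal current in $K$. Hence $P'-P=\partial W$ for a real cellular chain $W$ of $K$.

Let $W'$ be obtained by rounding the coefficients of $W$ to nearest integers. The chain
\[
P''=P'-\partial W'=P+\partial(W-W')
\]
has integer coefficients, and
\begin{equation}\label{P2}
\ms(P'')\le\ms(P)+Cs^{-n}s^m=\ms(P)+Cs^{-q}.
\end{equation}
The integral cycle $T=R-Q-P''$ is homologous to $T_0$ in $K$ over $\Z$. Thus $\pi_\#T$ represents $\sigma$. Since $\pi_\#R=R$, we get
\[
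\cA(\sigma)\le\ms(R)+C\big(\ms(Q)+\ms(P'')\big),
\]
and the lemma follows from \eqref{deform} and \eqref{P2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986), 1--28.

\bibitem{AST} L.~Ambrosio, F.~Stra and D.~Trevisan, \emph{A PDE approach to a 2-dimensional matching problem}, Probab. Theory Related Fields \textbf{173} (2019), 433--477.

\bibitem{AL} B.~Ammann and C.~L\"oh, \emph{A quadratic lower bound for the number of minimal geodesics}, arXiv:2311.01626.

\bibitem{BGV} N.~Berline, E.~Getzler and M.~Vergne, \emph{Heat Kernels and Dirac Operators}, Springer, 1992.

\bibitem{Burago} D.~Burago, \emph{Periodic metrics}, Adv. Soviet Math. \textbf{9} (1992), 205--210.

\bibitem{CS} F.~Cerocchi and A.~Sambusetti, \emph{Quantitative bounded distance theorem and Margulis' lemma for $\Z^n$-actions, with applications to homology}, arXiv:1412.6516.

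\bibitem{DDG} G.~De Philippis, A.~De Rosa and F.~Ghiraldin, \emph{Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. \textbf{71} (2018), 1123--1148.

\bibitem{FedGMT} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Fed74} H.~Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. \textbf{24} (1974), 351--407.

\bibitem{FF} H.~Federer and W.~H. Fleming, \emph{Normal and integral currents}, Ann. of Math. (2) \textbf{72} (1960), 458--520.

\bibitem{Gromov} M.~Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999.

\bibitem{Lawson} H.~B. Lawson, Jr., \emph{The stable homology of a flat torus}, Math. Scand. \textbf{36} (1975), 49--73.

\bibitem{Liu} Z.~Liu, \emph{Homologically area-minimizing surfaces that cannot be calibrated}, arXiv:2310.19860.

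\bibitem{Morgan} F.~Morgan, \emph{Area-minimizing currents bounded by higher multiples of curves}, Rend. Circ. Mat. Palermo (2) \textbf{33} (1984), 37--46.

\bibitem{Stein} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{TY} H.~V. Tran and Y.~Yu, \emph{Optimal convergence rate for periodic homogenization of convex Hamilton--Jacobi equations}, arXiv:2112.06896.

\bibitem{White} B.~White, \emph{The least area bounded by multiples of a curve}, Proc. Amer. Math. Soc. \textbf{90} (1984), 230--232.

\bibitem{LCYoung} L.~C. Young, \emph{Some extremal questions for simplicial complexes. V. The relative area of a Klein bottle}, Rend. Circ. Mat. Palermo (2) \textbf{12} (1963), 257--274.

\bibitem{RYoung} R.~Young, \emph{Quantitative nonorientability of embedded cycles}, Duke Math. J. \textbf{167} (2018), 41--108.

\end{thebibliography}

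\end{document}
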